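\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,url}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tn}{T_{\mathrm{nbr}}}
\newcommand{\Tm}{T_{\mathrm{mm}}}
\newcommand{\dnt}{{\sc Dynamic Neighbor Testing}}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mate}{mate}

\title{An Almost-Linear Algorithm for Maximum Matching in Disk Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A maximum matching in the intersection graph of $n$ disks of arbitrary radii, or of
$n$ fat triangles, can be computed in $n^{1+o(1)}$ expected time. We derive this from
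a reduction that holds for all graphs, bipartite or not. It solves the problem with
$n^{1+o(1)}$ operations on data structures that test whether a vertex has a neighbor
in a dynamic set, and with $n^{o(1)}$ calls to a matching algorithm for sparse graphs.
The reduction also shows that general matching has randomized communication complexity
$n^{1+o(1)}$ and quantum query complexity $n^{3/2+o(1)}$.
\end{abstract}

\section{Introduction}

Maximum matching is one of the oldest problems in combinatorial optimization.
Edmonds~\cite{Edmonds} solved it in polynomial time by growing an alternating forest
and shrinking odd cycles. For a graph with $n$ vertices and $m$ edges, Micali and
Vazirani~\cite{MV} obtained a running time of $O(m\sqrt n)$, and a recent
preprint~\cite{OpenAI} obtains $(n+m)^{1+o(1)}$.

This does not settle the problem for graphs that are described implicitly. The
\emph{intersection graph} of $n$ objects in the plane has a vertex for every object and
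an edge for every intersecting pair; for disks it is known as a \emph{disk graph}.
A disk graph is specified by $3n$ numbers but may have $\Theta(n^2)$ edges.
Breadth-first search does not need to look at these edges. De~Berg and
Cabello~\cite{dBC}, improving on Kaplan et al.~\cite{KMRSS} and Klost~\cite{Klost},
compute a shortest-path tree in $O(n\log n)$ time for disks and in $O(n\log^2 n)$ time
for \emph{fat triangles}, whose angles are bounded from below by a constant. Can a
maximum matching also be found in time close to linear in the number of objects?

Previous results need an extra assumption or give an approximation. Bonnet, Cabello,
and Mulzer~\cite{BCM} solve the problem for unit disks in $O(n^{\omega/2})$ time, where
$\omega>2$ is an exponent of matrix multiplication. They first reduce the depth of the
arrangement to a constant, and their bound grows polynomially with the ratio between
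the largest and the smallest radius. Har-Peled and Yang~\cite{HY} handle arbitrary
radii in near-linear time, but only up to a factor $1-\eps$. For bipartite instances,
Efrat, Itai, and Katz~\cite{EIK} implement the Hopcroft--Karp algorithm in roughly
$n^{3/2}$ time. Cabello, Cheng, Cheong, and Knauer~\cite{CCCK} combine biclique covers
with fast maximum flow, and match points to congruent disks in $O(n^{4/3+\eps})$ time.
Since $n$ points and $n$ lines can have $\Theta(n^{4/3})$ incidences, one cannot expect
biclique covers to lead to a near-linear bound.

\subparagraph{Our results.}
We compute a maximum matching in any disk graph in $n^{1+o(1)}$ expected time, with no
dependence on the radii or the depth. The same bound holds for fat triangles, and for
line segments we obtain $O(n^{4/3+\eps})$.

These bounds follow from a reduction that involves no geometry
(Theorem~\ref{thm:framework}). It accesses the graph only by asking whether a vertex has
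a neighbor in a dynamic set. It performs $n^{1+o(1)}$ such queries and updates, and it
solves $n^{o(1)}$ matching problems with $O(n\log n)$ edges each. Our running times use
the preprint~\cite{OpenAI} for these sparse problems. The reduction itself does not
depend on that preprint, and neither do the following two consequences.

First, if the edges of a graph are divided between two players, then they can find a
maximum matching by exchanging $n^{1+o(1)}$ bits. Blikstad et al.~\cite{BBEMN} proved a
near-linear bound for bipartite graphs and left general graphs open. Second,
$n^{3/2+o(1)}$ quantum queries to the adjacency matrix suffice. The best earlier bound
we know for general graphs is $O(n^{7/4})$~\cite{KW}, and $\Omega(n^{3/2})$ queries are
necessary~\cite{Zhang}.

Our algorithm is a version of Edmonds' search in which every vertex of the forest must
draw some flow from the free vertices. An interior-point method maintains this flow and
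gives each vertex a \emph{price}. The forest grows where prices are low and is dissolved
where they are high. The flow supplies short alternating paths, and the prices tell us
which edges of the implicit graph are needed. To bound the work, we lock some flow on
an arc while its dual slack is small and release it once the slack is much larger. Each
such round trip lowers the barrier potential by a large amount, so it cannot happen often.

\subparagraph{On the model of computation.}
We work in the real RAM with random bits. We treat the powers in the barrier function
as exact; polylogarithmic precision is enough, since all estimates have slack. Logarithms
are to base~2, and $n$ is assumed to be larger than a suitable constant.

\section{The framework}\label{sec:framework}

Let $G=(V,E)$ be a graph on $n$ vertices and let $\nu(G)$ be the size of a maximum
matching. We access $G$ only through a data structure for the following problem, of
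which we use many instances.
\begin{quotation}
\noindent\dnt. Maintain an initially empty set $S\subset V$ under insertions and
deletions. Given a vertex $v\notin S$, decide whether $v$ has a neighbor in~$S$.
\end{quotation}
Let $\Tn(n)$ be the amortized expected time per operation. The answers are determined by
$G$ and $S$, so a randomized structure only has to work against an oblivious adversary.
Standard transformations give a more convenient tool, which we call a \emph{pair structure}.

\begin{lemma}\label{lem:pair}
Consider disjoint sets of red and blue vertices with real keys, under insertions and
deletions. In $O(\Tn(n)\polylog n)$ amortized time per update, we can maintain an edge
from a red vertex to a blue vertex whose key is at least as large, if such an edge exists.
\end{lemma}
\begin{proof}
Store a set in a weight-balanced tree on the keys, with a neighbor-testing structure at
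each node~\cite{WL}. One descent finds the neighbor of a query vertex that has the largest
or the smallest key. This is a dynamic nearest-neighbor structure for the function that
equals $\mathrm{key}(u)-\mathrm{key}(v)$ on adjacent red--blue pairs $(u,v)$ and $\infty$
on all other pairs. Eppstein's reduction~\cite{Eppstein} applies to any binary function,
and maintains its minimum with $O(\log^2 n)$ amortized nearest-neighbor operations per update.
\end{proof}

Sections~\ref{sec:tools} and~\ref{sec:search} prove the next proposition.

\begin{proposition}\label{prop:search}
Given a matching $M$ and an integer $1\le k\le n$, we can do one of the following in
$n^{1+o(1)}\Tn(n)$ expected time:
\begin{enumerate}[(i)]
\item conclude correctly that $\nu(G)-|M|<k$, or
\item output a non-empty list of at least $k/n^{o(1)}$ augmenting paths for $M$, such that
      each vertex lies on $O(\log n)$ of them.
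\end{enumerate}
\end{proposition}

The paths may overlap, but their union contains a larger matching.

\begin{lemma}\label{lem:round}
Let $P_1,\ldots,P_p$ be augmenting paths for $M$ such that each vertex lies on at most
$c$ of them. Then $M\cup P_1\cup\dots\cup P_p$ contains a matching of size at least $|M|+p/(2c)$.
\end{lemma}
\begin{proof}
It suffices to show that $x:=\chi_M+\frac1{2c}\sum_i(\chi_{M\triangle P_i}-\chi_M)$ lies
in the matching polytope~\cite{EdmondsP}. Non-negativity and the degree constraints are
immediate. Let $S$ be an odd set, and let $Z\subseteq S$ consist of the vertices that $M$
does not match inside $S$. Note that $|Z|$ is odd. Augmenting along $P_i$ increases the
number of matching edges inside $S$ by at most $\lfloor |Z\cap V(P_i)|/2\rfloor$.
If $|Z|=1$ this is zero, so $x(E[S])\le(|S|-1)/2$. If $|Z|\ge3$ then
$x(E[S])\le(|S|-|Z|)/2+|Z|/4\le(|S|-1)/2$.
\end{proof}

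\begin{theorem}\label{thm:framework}
Let $G$ be a graph on $n$ vertices. Suppose that
\begin{enumerate}[(i)]
\item \dnt{} in $G$ takes $\Tn(n)$ amortized expected time, and
\item a maximum matching in an explicit graph with $n$ vertices and $O(n\log n)$ edges can
      be found, with probability at least $2/3$, in $\Tm(n)$ time.
\end{enumerate}
Then a maximum matching in $G$ can be computed in
$n^{1+o(1)}\Tn(n)+n^{o(1)}\Tm(n)$ expected time. The output is always correct.
\end{theorem}
\begin{proof}
Start with $M=\emptyset$ and $k=2^{\lfloor\log n\rfloor}$, and apply
Proposition~\ref{prop:search} repeatedly. In case~(i), stop if $k=1$ and halve $k$
otherwise. In case~(ii), run the sparse algorithm on the union of $M$ and the paths until
it returns a matching of the size promised by Lemma~\ref{lem:round}, and replace $M$ by
that matching. At all times $\nu(G)-|M|<2k$, and each replacement gains $k/n^{o(1)}$ edges.
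Hence there are $n^{o(1)}$ rounds for each value of~$k$.
\end{proof}

\noindent\emph{Remark: relation to earlier frameworks.}
The shortest-path algorithms in~\cite{dBC,Klost} also reduce to intersection tests. They
can use static tests, because an object is relevant for only a few levels of the search.
In Edmonds' search a vertex can change its role many times, and most of our work goes into
bounding the number of changes. Blikstad et al.~\cite{BBEMN} discover edges with a
cutting-plane method on fractional vertex covers. We also let dual variables select the
edges, but we have to deal with odd sets and can spend only $n^{o(1)}$ time per edge.

\section{Prices and atlases}\label{sec:tools}

We need two tools. The first maintains a flow and, implicitly, a price for every node. The
second makes the price differences that we need explicit.

\subparagraph{Maintaining prices.}
Our starting point is the dynamic min-ratio cycle solver of Chen, Kyng, Liu, Meierhans, and
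Probst Gutenberg.\footnote{The interface in Definition~3.7 of~\cite{CKLMP} does not list
deletions, resets of unreported arcs, or reading a single flow value. The first two are
updates of the underlying min-ratio cycle structure, which is fully dynamic. The third is a
query to the link-cut trees in which the solver stores the flow.}

\begin{theorem}[{\cite[Section 3]{CKLMP}}]\label{thm:solver}
There are $\gamma=n^{o(1)}$ and a deterministic data structure with the following
properties. It is given $q,\eps\in[1/n,1]$ and stores a directed multigraph with at most
$n^2$ nodes and arcs. Each arc has a flow $f_e$, a length $s_e>0$, and a gradient $g_e$,
where $s_e$, $1/s_e$, and $|g_e|$ are at most $2^{\polylog n}$. In $n^{o(1)}$ amortized
time we can insert or delete an arc, read its flow, reset its length and gradient, or
request a \emph{step}. A request has one of two outcomes.
\begin{itemize}
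\item The structure certifies that $g\cdot\Delta\ge-q\sum_e s_e|\Delta_e|$ for every
      circulation $\Delta$, where $\Delta$ may have negative entries.
\item It makes a step: it adds to $f$ a circulation $\Delta$ with $\sum_e s_e|\Delta_e|\le\eps$
      and $g\cdot\Delta=-q\eps/\gamma$. It then reports a set of arcs that includes every
      arc whose flow has changed by more than $\eps/s_e$ since its last reset.
\end{itemize}
If all reported arcs are reset, then the first $t$ steps produce at most $\gamma t$ reports.
\end{theorem}

Put $\eta:=n^{-10}$ and $\lambda:=20\log n$. We build a network $H$ with a root $z$ by
inserting at most $n^2$ arcs. Each arc has an \emph{initial flow} in $[\eta,n^2]$, which
is $\eta$ unless stated otherwise. Afterwards flows change only through steps. So if a
deleted arc is considered to keep its last flow, then
\begin{equation}\label{eq:cons}
\text{the flows minus the initial flows form a circulation.}
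\end{equation}
We split each flow as $f_e=x_e+r_e$ into a \emph{free part} $x_e>0$ and a \emph{reserve}
$r_e\ge0$, which is initially zero. Our potential is the following sum over the present arcs:
\[
\Psi:=\sum_e\big(\eta f_e+\lambda x_e^{-1/\lambda}\big).
\]
The power barrier is due to Chen et al.~\cite{CKLPPS}, and inserting arcs with a tiny flow
follows van den Brand, Liu, and Sidford~\cite{BLS}. The derivative of $\Psi$ with respect
to $x_e$ is $\eta-s(x_e)$, where $s(x):=x^{-1-1/\lambda}$.

An arc with a reserve has a \emph{selling point} $t'_e$. To \emph{refresh} an arc $e$ we
first move flow from $r_e$ to $x_e$ until $s(x_e)\le t'_e$ or $r_e=0$. If this uses up a
reserve, then $e$ is \emph{exhausted} from then on. Next we set $\bar x_e:=x_e$,
$s_e:=s(\bar x_e)$, and $g_e:=\eta-s_e$. New arcs are refreshed at once.

An arc with $s_e\le2t$ may be \emph{funded at level $t$}, at most once in its life. This
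means that we choose $t'_e\ge12t$, move $1/(12t)$ from $x_e$ to $r_e$, and refresh $e$. The
\emph{yield} of $e$ is $t'_e/(12t)$; unfunded arcs have yield zero. Observe that a funded arc
with $s_e>t'_e$ must be exhausted.

Fix $q=1/n^{o(1)}$ with $q\le1/100$, and put $\eps:=q/(20\gamma)$ and
$\Gamma:=q\eps/(2\gamma)$. To \emph{center} the network, we request steps and refresh the
reported arcs until we get the certificate.

\begin{lemma}\label{lem:prices}
Let $m\le n^2$ be the number of arcs inserted so far.
\begin{enumerate}[(i)]
\item $\Gamma\cdot(\text{number of steps})+(\text{total yield of the exhausted arcs})\le3\lambda m$.
\item Every arc satisfies $1/(3s_e)\le x_e\le n^{13}$ and
      $f_e\cdot\min(s_e,n)\le3+(\text{yield of }e)$.
\item After centering there are \emph{prices} $y$ with $y_z=0$ such that the \emph{slack}
      $\rho(u,v):=\eta+y_u-y_v$ satisfies $|\rho(u,v)-s_e|\le qs_e$ for every arc $e=(u,v)$.
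\end{enumerate}
\end{lemma}
\begin{proof}
We show by induction that $\Psi\le3\lambda m\le n^3$. This bound gives
$2^{-O(\log^2n)}\le x_e\le n^{13}$, so Theorem~\ref{thm:solver} applies and
$s_e\bar x_e=\bar x_e^{-1/\lambda}\ge1/2$. We always have $s_e|x_e-\bar x_e|\le2\eps$, even
during a step. Hence $|x_e-\bar x_e|\le4\eps\bar x_e$ and $|s(x_e)-s_e|\le10\eps s_e$.
The lower bound on $x_e$ in~(ii) follows. For the last bound in~(ii), note that
$\bar x_es_e\le2$ if $\bar x_e\ge1/n$, that $\bar x_en\le1$ otherwise, and that $r_es_e$ is
at most the yield.

A step changes $\Psi$ by at most $-q\eps/\gamma+10\eps^2=-\Gamma$. An insertion adds at most
$1+2\lambda$, and a deletion adds nothing. Funding moves at most half of $x_e$, so it adds at
most $s(x_e/2)/(12t)\le1$. Releasing a reserve lowers $\Psi$ at rate at least $t'_e$, hence by
at least the yield if the arc gets exhausted. This completes the induction, and (i) follows
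because $\Psi\ge0$.

For~(iii), give each arc $e$ the weight $g_e+qs_e$ and its reversal the weight $-g_e+qs_e$.
The certificate says that there is no negative cycle, so a feasible potential $y$ exists.
\end{proof}

The prices are never computed, and one step may change most of them.

\subparagraph{Atlases.}
Consider an undirected multigraph in which each edge $uv$ has a \emph{label} $a(u,v)=-a(v,u)$,
and fix $\delta>0$. A vector $y$ \emph{fits} if $|y_v-y_u-a(u,v)|\le\delta$ for all edges.
A \emph{chart} is a set $Z$ of nodes with a value $\val_Z(v)$ for each $v\in Z$. An
\emph{atlas} is a collection of charts in which each node has a \emph{home chart} that contains
it. A pair of nodes is \emph{covered} if one of them lies in the home chart of the other.

The graph is initially empty. An update adds an isolated node, deletes an edge, inserts an edge
between an \emph{uncovered} pair, or changes any number of labels by at most $\delta$ each. We are
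promised that after every update some unknown $y$ fits, and that at most $n^2$ nodes and edges are
ever inserted.

\begin{lemma}\label{lem:atlas}
There is an $h=n^{o(1)}$, independent of $\delta$, for which an atlas with the following properties
can be maintained explicitly, in $n^{o(1)}$ amortized time per changed node, edge, or label.
\begin{enumerate}[(i)]
\item Each node lies in at most $h$ charts.
\item Any two nodes $u,v$ of a chart $Z$ are joined by a walk with at most $h$ edges, and
      $\val_Z(v)-\val_Z(u)$ differs from $y_v-y_u$ by at most $h\delta$ for every $y$ that fits.
\item The number of edge insertions is at most $h$ times the number of nodes plus $h$ times the
      number of edge deletions.
\item Only an edge insertion can cause an uncovered pair to become covered.
\end{enumerate}
\end{lemma}

The proof uses two known results. Consider a graph with integer node weights
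$2\deg(x)\le\wt(x)\le n^{O(1)}$. Call it a \emph{$\phi$-expander} if each cut $(S,\bar S)$ has at least
$\phi\min(\wt(S),\wt(\bar S))$ edges.
\begin{itemize}
\item \emph{Decomposition}~\cite[Section 2]{LS}. For some $\phi=2^{-O(\sqrt{\log n})}$, the nodes can be
      partitioned into sets that induce $\phi$-expanders, with the number of edges between the sets at
      most $1/100$ of the total weight. This takes $n^{o(1)}$ time per node and edge.
\item \emph{Pruning}~\cite[Theorem 1.3]{SW}. In a $\phi$-expander under edge deletions we can maintain
      a growing set of pruned nodes whose complement induces an $\Omega(\phi)$-expander. After $i$
      deletions the pruned weight is $O(i/\phi)$ and the time spent is $O(i\phi^{-2}\log n)$. (Pad the
      degrees to the weights with self-loops, and prune all nodes once the number of deletions allowed
      in~\cite{SW} is exceeded.)
\end{itemize}

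\begin{proof}[Proof of Lemma~\ref{lem:atlas}]
Put $b:=\lceil n^{1/\log\log n}\rceil$ and $A:=\lceil\log^2n\rceil$.

\medskip\noindent\emph{Clusters and charts.}
Each node has a current \emph{token}. To \emph{restart} a node is to give it a new token; the old one
stays in the structure and still stands for that node. Let $N$ be the number of tokens created. An
update will restart each node $O(1)$ times, so $N\le n^{O(1)}$. The tokens are the leaves of a forest
of \emph{clusters}. A token is a cluster of rank~0, and a cluster of rank $i+1$ has at least $b/100$
children of rank~$i$. So all ranks are at most some $r=O(\log\log n)$. The size $|C|$ of a cluster is
the number of tokens below it, and a \emph{top cluster} is one without a parent. Each top cluster
also has one of $O(\log n)$ \emph{tiers}, which is zero for rank~0.

A new edge is \emph{loose}. It stops being loose when it is deleted, or when the token or the top
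cluster of an endpoint changes. Each top cluster $C$ defines a chart. It is the home of the nodes whose
current token lies below $C$, and it also contains their neighbors along loose edges. Since only
uncovered pairs are joined, the loose edges of a node lead to distinct top clusters.

Let $d$ be $b$ times the number of possible (rank, tier) pairs. When a node has $d$ loose edges, we select
$b$ of them that lead to clusters of the same rank $i$ and tier~$j$. They form a \emph{star}, whose
\emph{leaves} are the current tokens at their other ends. If $i=0$, then the leaves become the children of
a new cluster. If $i\ge1$, then we put the star into \emph{pool} $(i,j)$ and restart the nodes at the leaves.
In both cases the $b$ edges stop being loose. This gives~(i).

\medskip\noindent\emph{Pools.}
A pool holds clusters and stars, and its size is the total size of its clusters. A new cluster $C$ of rank
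$i\ge1$ enters pool $(i,0)$. Its \emph{quota} is $\lceil|C|/A\rceil$, which is at most $2|C|/A$ because
$|C|\ge b$. When the number of leaves that the stars of pool $(i,j)$ have in $C$ reaches the quota, $C$ is
\emph{full} in that pool and is also added to pool $(i,j+1)$. The tier of a top cluster is the index $j$
of the last pool containing it.

When the full clusters account for at least half the size $P$ of pool $(i,j)$, we \emph{flush} the pool:
we merge clusters as described below, empty all pools $(i,j')$ with $j'\ge j$, and return those clusters
of pool $(i,j)$ that are still top clusters to that pool. Thus, between updates, each pool has at most half
the size of the preceding one, and there are $O(\log n)$ tiers.

The merging ensures that clusters of total size at least $P/20$ in the pool have a parent. If clusters of
total size $P/4$ already have one, we do nothing. Otherwise the full top clusters have total size at least
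$P/4$. Form the bipartite graph on these clusters and the stars of the pool, with an edge for each leaf that
lies in one of the clusters. It has at least $P/(4A)$ edges and at most $2P/(Ab)$ stars. Give each star weight
$2b$ and each cluster twice its quota. The total weight is at most $8P/A$, so the expander decomposition cuts
at most $0.08P/A$ edges. The parts with fewer than $b/100$ clusters contain at most $0.02P/A$ edges, since
their stars have degree less than $b/100$. For each of the other parts we create a cluster $Q$ whose children
are the clusters in the part, and we store the part as the expander $X_Q$. These parts contain at least
$0.15P/A$ edges, so their clusters have total size at least $P/20$. For a cluster $Q$ of rank~1, we let $X_Q$
be the graph $K_{1,b}$ on the star and its leaves, with weights $2b$ and~2.

A flush discards $O(P/A)$ leaves, and it permanently removes clusters of total size at least $P/20$ from the
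flushed pool. The clusters above a given token enter $O(r\log n)$ distinct pools. Hence the number of restarts
caused by stars, including the stars still in the pools, is $O(Nr\log n/A)\le N/2$.

\medskip\noindent\emph{Deletions.}
We apply pruning to each $X_Q$. A token is the only \emph{member} of itself, and the members of $Q$ are the
members of its unpruned children. Consider an edge of $X_Q$ that stands for a leaf $p$ in a child $C$. We
delete it from $X_Q$ as soon as the underlying edge is deleted or $p$ is not a member of $C$; this may be right
after $Q$ is created. A node is restarted when its current token is no longer a member of its top cluster.
Restarts do not cover new pairs, which gives~(iv).

Let $D$ be the number of edge deletions, and let $\ell_i$ be the number of tokens that lie below a cluster of
rank $i$ without being members of it. A child $C$ has $|C|\le A\wt(C)$. Therefore $\ell_0=0$ and
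$\ell_{i+1}\le\ell_i+O(A/\phi)(D+\ell_i)$, so $\sum_i\ell_i\le n^{o(1)}D$. It follows that $N$ is at most twice
the number of nodes plus $n^{o(1)}D$. Each token has at most $r+1$ top clusters over time, so at most
$D+d(r+1)N$ edges are ever inserted. This proves~(iii).

On the unpruned part of $X_Q$, consider the lazy random walk that leaves $x$ along each edge with probability
$1/\wt(x)$. By Cheeger's inequality there is a $T=O(\phi^{-2}\log n)$ such that the diameter is at most $T$ and
any two $T$-step distributions have total variation distance at most $1/2$. By induction, members of a cluster
of rank $i$ are joined by walks with $O(T)^i$ edges. This proves the first half of~(ii).

\medskip\noindent\emph{Values.}
Put $\delta_i:=(14T)^i\delta$. For each member $p$ of a cluster $C$ of rank $i$ we keep a value $\val_C(p)$, with
the following invariant: for every fitting $y$ there is a number $o_C$ such that
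$|\val_C(p)+o_C-y_p|\le\delta_i$ for all members~$p$. In rank~0 the value is zero. For a cluster $Q$ of rank $i+1$
we keep a number $\pi(x)$ at each unpruned node $x$ of $X_Q$, and we set $\val_Q(p):=\val_C(p)+\pi(C)$ for $p$ in
the child~$C$. A chart uses the values of its top cluster, extended along loose edges by adding the label. So the
invariant implies the second half of~(ii).

Consider the edge of $X_Q$ between a star $S$ with center $w$ and a child $C$ with leaf $p$. Its \emph{residual} is
$\val_C(p)+\pi(C)-\pi(S)-a(w,p)$. The \emph{force} on a node of $X_Q$ is the sum of the residuals of its edges,
negated if the node is a star. After an update we process the affected clusters from the bottom up. As long as the
force on some $x$ exceeds $2\delta_i\wt(x)$ in absolute value, we move $\pi(x)$ by $\delta_i$ in the opposite
direction. Such a move lowers the sum of the squared residuals by at least $\delta_i^2\wt(x)$. In a new cluster we
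start with residual zero on the edges of a breadth-first tree.

Fix a fitting $y$, and let $\xi(C):=\pi(C)-o_C$ and $\xi(S):=\pi(S)-y_w$. A residual differs from $\xi(C)-\xi(S)$ by
at most $2\delta_i$. So the force on $x$ differs from $\sum_{x'\sim x}(\xi(x)-\xi(x'))$ by at most $\delta_i\wt(x)$.
This has two consequences. First, $\xi(x)$ moves only towards the value of a neighbor that is more than $2\delta_i$
away, so the range of $\xi$ does not grow during the moves. Second, when the moves stop, averaging $\xi$ over one step
of the random walk changes each entry by at most $3\delta_i$. Averaging over $T$ steps halves the length of the range,
so this length is at most $12T\delta_i$. This proves the invariant for $Q$, and it shows that all residuals are at most
$\delta_{i+1}$ in absolute value.

It remains to bound the number of moves. Suppose that one update changes values of rank $i$ by at most $c_i$. Then the
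range of $\xi$ has length at most $T(c_i+2\delta_{i+1})$ before the moves, so we may take
$c_{i+1}=c_i+T(c_i+2\delta_{i+1})$. Hence all residuals are always at most $B\delta$ in absolute value, for some
$B=T^{O(r)}$. Each changed label, changed value in a child, or new edge of $X_Q$ therefore adds at most $(B\delta)^2$
to the sum of the squared residuals. A move of $x$ takes $O(A\wt(x))$ time and changes at most $A\wt(x)$ values of~$Q$.
Let $u$ be the total number of label changes and $u_i$ the total number of value changes in rank $i$. We get
$u_{i+1}\le u_i+AB^2(u_i+u+N)$, and so $u_r\le T^{O(r^2)}(u+N)=n^{o(1)}(u+N)$. A change in a top cluster affects at most
$d+1$ chart entries. All other work is $n^{o(1)}$ per token and edge.
\end{proof}

\section{The search}\label{sec:search}

We now prove Proposition~\ref{prop:search}. With $c_0$ a sufficiently large constant, we choose the parameters in the
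following order; $\Gamma$ is determined by $q$ as in Section~\ref{sec:tools}.
\begin{gather*}
K:=\lceil288\lambda h\rceil,\qquad q:=\frac1{100hK},\qquad R:=\lceil24\lambda\gamma/\Gamma\rceil,\qquad
J:=R\lceil16\log n\rceil,\\
\beta:=c_0(hJ+K\log n),\qquad L:=576\lambda\beta,\qquad U:=17L\beta n/k,\qquad\Lambda:=5LU.
\end{gather*}
We may assume that $h$ is an integer. Both $U$ and $\Lambda$ are $n^{1+o(1)}/k$, while $K$, $1/q$, $R$, $J$, $\beta$,
and $L$ are $n^{o(1)}$.

An \emph{item} is an edge of $M$ or a free vertex. Each item has a weight, which is initially~1, and $w(v)$ denotes the
weight of the item containing~$v$. Whenever we record an augmenting path we double the weights of its items, as in
multiplicative-weights algorithms for packing paths~\cite{GK}. Every recorded path will have weight at most
$W=O(\Lambda\log^2n)$. We stop as soon as $\lceil n/W\rceil$ paths have been recorded. Until then the total weight is
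at most $2n$. So each vertex lies on $O(\log n)$ paths, and we are in case~(ii) of the proposition.

\subparagraph{The network.}
We speak of vertices and edges in $G$, and of nodes and arcs in $H$. Initially $H$ consists of the root. A \emph{sink arc}
is an arc to the root. Every other node is created with a sink arc, called its \emph{spare}, so all prices are at least
$-\eta$. A node is \emph{cheap} if its spare has $s_e\le2$, and \emph{expensive} if its spare has $s_e>L$. To \emph{buy} at
a cheap node, we fund its spare at level~1 with selling point $L/4$, and insert a new spare. The funded arc is called a
\emph{purchase}.

A \emph{unit} has a \emph{base} $v\in V$ and consists of an \emph{entry} node and a set of nodes called its \emph{body}.
The body contains the \emph{exit} node, which represents~$v$. If $v$ is matched, then the entry represents $\mate(v)$. If
$v$ is free, then there is an arc from the root to the entry. The \emph{stem} of the unit is an arc $e$ from the exit to the
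entry with initial flow $U$. We call $U-f_e$ the \emph{throughput} of the unit. Thus the stem acts as an arc of capacity $U$
from the entry to the exit.

A new unit is a \emph{bud}, and its body is just the exit. A bud may later \emph{open} and become a \emph{blossom}, and
blossoms may be merged. The nodes in the bodies of the blossoms, and the vertices they represent, are \emph{outer}. The nodes
of the current units are \emph{live}. When a unit is dissolved or discarded, its nodes stay in $H$ as \emph{ghosts} and no
longer represent anything.

A pair $(u,v)$ is \emph{eligible} if $u$ is a cheap outer node, $v$ is the entry of a current unit, and the two represent
adjacent vertices. To \emph{connect} such a pair, we insert the arc $(u,v)$ and buy at~$u$. Arcs created in this way are
\emph{graph arcs}. We maintain three invariants.
\begin{itemize}
\item The bodies of the blossoms represent disjoint sets of vertices. For each such set $B$, the matching $M$ pairs up the
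      vertices of $B$ other than the base. Moreover, $B$ is factor-critical, that is, it has a perfect matching after any one
      vertex is removed. This holds already with the \emph{known} edges: those of $M$, those of the graph arcs, and the bridges
      used in Rule~4 below.
\item The entries of the current units represent distinct vertices, none of which is outer. The base of a bud is not outer.
\item No arc leads from a ghost to a live node, and no arc enters a body from outside.
\end{itemize}

\subparagraph{The layers.}
To decide which pairs to connect, we keep an atlas on the nodes of $H$ for each \emph{layer} $j=1,\ldots,J$. Put
$t_j:=1000L\cdot2^{-j/R}$. The edges of layer $j$ are the graph arcs that were assigned to it and are neither exhausted nor
deleted. They are funded at level $t_j$ with selling point $Kt_j$, and their labels are the gradients $g_e$. By
Lemma~\ref{lem:prices}(iii) the prices fit with $\delta=qKt_j$, so the charts of layer $j$ have error at most $t_j/100$.
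Layer~0 has one chart, which contains all nodes and has all values equal to zero. If no live node is expensive, then its error
on the live nodes is at most $t_0/100$.

After each centering we update the atlases. We first delete edges. We then move the changed labels linearly to their new values
in $1/q$ batches; in between, convex combinations of the old and new prices fit. An insertion, if there is one, comes last.

An eligible pair $(u,v)$ is a \emph{candidate} for layer $j$ if it is uncovered in layer $j$ and some chart $Z$ of layer $j-1$
contains both nodes and has $\eta+\val_Z(u)-\val_Z(v)\le t_j$.

\begin{lemma}\label{lem:cover}
Suppose that no live node is expensive, and let $i\ge1$. If an eligible pair has slack at most $0.9t_i$ and is not a candidate for
any of the layers $1,\ldots,i$, then it is covered in layer~$i$.
\end{lemma}
\begin{proof}
By induction the pair lies in a common chart of layer $i-1$. The slack estimated from this chart is at most
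$0.9t_i+t_{i-1}/100\le t_i$. Since the pair is not a candidate for layer $i$, it is covered there.
\end{proof}

\subparagraph{The rules.}
We repeatedly apply the first rule that is applicable, and then center the network.
\begin{enumerate}
\item \emph{Dissolve.} If a live node is expensive, compute the set $\mathcal Z$ of units given by Lemma~\ref{lem:region} below,
      and turn their nodes into ghosts. Delete each graph arc $e$ from $\mathcal Z$ to a remaining unit, and insert
      $\lceil4Lf_e\rceil$ \emph{compensating} sink arcs at its head.
\item \emph{Grow.} If the exit of a bud with base $v$ is cheap, buy there. If this is the $w(v)$-th purchase of the bud, open it,
      and discard the bud with base $\mate(v)$ if there is one.
\item \emph{Sprout.} If a free vertex is not the base of a unit, create a bud for it. Otherwise, suppose that a cheap outer node $u$
      represents a neighbor of a matched vertex $v$ that is neither outer nor represented by an entry. Create a bud with base
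      $\mate(v)$, and connect $u$ to its entry.
\item \emph{Bridge.} If an edge of $G$ joins outer vertices of two different blossoms, and the node of at least one endpoint is cheap,
      apply Lemma~\ref{lem:bridge} to this \emph{bridge}. If the lemma yields a new blossom, form its body: join the merged bodies and
      entries along a spanning tree, with two opposite \emph{tie arcs} per tree edge. If it yields an augmenting path, record the path.
      Then insert, at the exit of each blossom, as many sink arcs as the total increase in weight of the items that meet the blossom.
\item \emph{Connect.} Take the smallest $j$ for which there is a candidate, connect it by an arc $e$, and center. If now $s_e\le2t_j$,
      assign $e$ to layer $j$ and fund it. Otherwise the application is a \emph{failure}, and $e$ stays in $H$ without a layer.
\end{enumerate}
The atlas insertion in Rule~5 is legal by Lemma~\ref{lem:atlas}(iv).

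\subparagraph{Dissolving.}
For a set $\mathcal Z$ of units, let $\vol(\mathcal Z)$ be one plus the number of graph arcs with their tail in $\mathcal Z$. We choose
$\mathcal Z$ by region growing~\cite{LR}.

\begin{lemma}\label{lem:region}
Given a unit with an expensive node, we can find in $O(\vol(\mathcal Z)\log n)$ time a set $\mathcal Z$ of units that contains it and has
the following properties. All nodes in the bodies of $\mathcal Z$ have price at least $0.4L$, so all purchases at these nodes are exhausted.
The graph arcs from $\mathcal Z$ to the other units have total flow $O(K\log n\cdot\vol(\mathcal Z)/L)$.
\end{lemma}
\begin{proof}
Run Dijkstra's algorithm from the given unit, in the graph whose nodes are the units and whose arcs are the graph arcs with lengths $s_e$.
Let $\mathcal Z_a$ be the ball of radius $a\le L/2$. The price drops by at most $(1+q)s_e$ along a graph arc. It drops by at most $\eta$ from
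an entry to its exit and along a tie arc. So the prices in the bodies of $\mathcal Z_a$ are at least $(1-q)L-(1+q)L/2-1\ge0.4L$, and their sink
arcs have $s_e>L/4$.

Split $[0,L/2]$ into $\lceil3\log n\rceil$ equal intervals. Stop at the first interval $[a,a']$ with $\vol(\mathcal Z_{a'})\le2\vol(\mathcal Z_a)$.
The integral over this interval of the flow leaving the ball is at most $\sum f_e\min(s_e,L)$, where the sum is over the graph arcs with their tail
in $\mathcal Z_{a'}$. By Lemma~\ref{lem:prices}(ii) this is at most $K\vol(\mathcal Z_{a'})$. The best radius in $[a,a']$ has the required property.
\end{proof}

\subparagraph{Handling a bridge.}
In this part no live node is expensive. Hence each sink arc at a live node has $s_e\le1.1L$, and it carries at least $1/(4L)$ flow by
Lemma~\ref{lem:prices}(ii). The \emph{mass} $\mu(B)$ of a blossom is the number of non-compensating sink arcs at its body. By the rules, $\mu(B)$ is
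at least the total weight of the items that meet $B$ plus the number of graph arcs with their tail in~$B$.

A \emph{backward walk} moves from a blossom as follows. It picks an arc into the entry of the blossom, with probability proportional to its flow. It
then goes to the blossom containing the tail of the arc, or it ends if the tail is the root. A move takes $n^{o(1)}$ expected time: we sample according
to the stored numbers $\bar x_e+r_e$, which are within a factor~2 of the flows, read $f_e$, and use rejection sampling.

\begin{lemma}\label{lem:walk}
Each blossom has mass at most $\Lambda$. Moreover:
\begin{enumerate}[(i)]
\item With high probability, a backward walk from any given blossom ends after visiting blossoms of total mass $O(\Lambda\log n)$, counted with multiplicity.
\item If the first blossom is drawn from a set $\mathcal A$ in proportion to mass, then the walk visits any fixed blossom with probability at most
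      $\Lambda/\mu(\mathcal A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tau(B)\le U$ be the throughput of a blossom $B$. We apply~\eqref{eq:cons} to its entry and to its body. The flow of each deleted arc into these nodes is
at most the flow on its compensating arcs, and the initial flows $\eta$ add up to at most $n^{-8}$. Hence the present arcs into the entry carry at least $\tau(B)$,
and the graph arcs that leave the body carry at most $\tau(B)-\mu(B)/(5L)$. If $p$ denotes the transition probabilities, we get
\begin{equation}\label{eq:walk}
\sum_B\tau(B)\,p(B,B')\ \le\ \tau(B')-\frac{\mu(B')}{5L}\ \le\ \tau(B')\,e^{-\mu(B')/\Lambda}.
\end{equation}
In particular $\mu(B')\le5L\tau(B')\le\Lambda$. Iterating the first inequality gives $\sum_{t\ge0}\mu p^t\le5L\tau\le\Lambda$ in every coordinate, which
proves~(ii).

Let $B_0,B_1,\ldots$ be the walk. Let $Y_t:=\exp(\sum_{i=1}^t\mu(B_i)/\Lambda)$ if $B_t$ exists, and $Y_t:=0$ otherwise. Iterating~\eqref{eq:walk} gives
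$\tau(B_0)\,\mathbb E[Y_t]\le\sum_B\tau(B)\le nU$, so $\mathbb E[Y_t]\le n\Lambda$. Each blossom has mass at least~1. So if the mass visited after $B_0$ ever exceeds
$c\Lambda\log n$, it does so for some $t\le c\Lambda\log n+1$. Markov's inequality and a union bound over $t$ prove~(i).
\end{proof}

\begin{lemma}\label{lem:bridge}
Given a bridge, we can find one of the following.
\begin{enumerate}[(i)]
\item A set of blossoms, including the two at the bridge, and a member $B^*$ of this set with the following property. The bodies of all these blossoms and the entries
      of all but $B^*$ can be merged into the body of one blossom, with the base, entry, and stem of $B^*$, without violating the invariants. The expected time is
      $n^{o(1)}$ per merged blossom and per arc into a merged entry.
\item An augmenting path of weight $O(\Lambda\log^2n)$, all of whose items meet blossoms. The expected time is $\Lambda n^{o(1)}$.
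\end{enumerate}
\end{lemma}
\begin{proof}
Define a directed graph $F$ on the root, the blossoms, their entries, and an extra node $t$. Its arcs are the arcs of $H$ into these entries, other than the stems; an arc
from each entry to its blossom; and arcs to $t$ from the two blossoms at the bridge. Blossoms have in-degree~1 and entries have out-degree~1, so arc-disjoint paths are
internally node-disjoint. By Lemma~\ref{lem:walk}(i), every node can be reached from the root. A \emph{pocket} is a set of nodes that contains $t$, does not contain the root,
and is entered by exactly one arc. By submodularity the intersection of two pockets is a pocket.

\medskip\noindent\emph{If there is a pocket.}
Let $A$ be the smallest pocket, and let $B^*$ be the head of the arc that enters it. Every node of $A$ can be reached from $B^*$ inside $A$. So $B^*\ne t$, and $A$ contains
both blossoms at the bridge. Minimality has three consequences. The node $B^*$ is a blossom, because an entry could be removed from $A$. Every node of $A$ can reach $t$ inside
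$A$. Finally, by Menger's theorem, $A$ contains two disjoint paths from $B^*$ to~$t$.

These two paths and the bridge form an odd alternating cycle through blossoms. Shrinking it, as in~\cite{Edmonds}, gives a factor-critical set $Y$ with the base of $B^*$. While
$A\setminus\{t\}$ has a node outside $Y$, there is a path in $A$ that leaves $Y$ by a graph arc, visits new entries and blossoms in turn, and returns by a graph arc to an entry in
$Y$. This is again an odd alternating cycle, and we shrink it into $Y$. So $A\setminus\{t\}$ is factor-critical. All arcs of $H$ into its entries come from within $A$, so it satisfies~(i).

Every backward walk from $A$ visits $B^*$. By Lemma~\ref{lem:walk}(ii) the blossoms in $A$ have total mass at most $\Lambda$, so at most $4\Lambda$ arcs have their head in $A$. We find
$A$ with the local-cut technique of Forster et al.~\cite{FNSYY}. For $a=1,2,4,\ldots$, until $a$ exceeds $8\Lambda$, we make $O(\log n)$ trials of the following kind. Search backwards
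from $t$ until $2a$ arcs have been scanned, and let $x$ be the head of a random scanned arc; if the root is reached earlier, let $x$ be the root. Temporarily reverse the path from $x$ to
$t$ in the search tree. Then search backwards from $t$ again, scanning at most $a$ arcs. If at most $a$ arcs have their head in $A$, then $x\notin A$ with probability at least $1/2$. In
that case no arc enters $A$ after the reversal, and the second search terminates inside $A$. Conversely, suppose that it terminates with a set $A'$ that does not contain the root. Then
$A'$ is a pocket and $x\notin A'$. Hence $x\notin A$, so $A'\subseteq A$, and thus $A'=A$.

\medskip\noindent\emph{If there is no pocket.}
Take a backward walk from one blossom at the bridge and erase its loops, to get a path $P$ from the root to $t$. Reverse $P$ temporarily. Search backwards from $t$ until the root is reached
or the set $\mathcal A$ of discovered blossoms has mass at least $2\Lambda$. One of these happens, because there is no pocket. We have $\mu(\mathcal A)\le3\Lambda$, and the search scans
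$O(\Lambda\log n)$ arcs. If the root was not reached, take $\Theta(\log n)$ backward walks whose first blossoms are drawn from $\mathcal A$ in proportion to mass. By Lemma~\ref{lem:walk}(ii),
with high probability no blossom lies on all these walks.

Let $F'$ be the subgraph of $F$ induced by the root, $t$, and the blossoms of $P$, of $\mathcal A$, and of the walks, together with their entries. We claim that $F'$ has two arc-disjoint paths
from the root to $t$. Otherwise there is a set $Y$ that contains $t$, does not contain the root, and is entered by only one arc of $F'$. This arc lies on $P$. After $P$ is reversed no arc enters
$Y$, so the search stayed inside $Y$. Then it did not reach the root, and all the walks use that one arc. So they share a blossom, which is a contradiction.

The two paths start at different free vertices. Since blossoms are factor-critical, the paths and the bridge expand to an augmenting path. The blossoms of $F'$ have total mass $O(\Lambda\log^2n)$.
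This bounds the weight of the items that meet them, and the number of known edges that we need. We run one linear-time augmenting-path search~\cite{GT} on these items and edges and the bridge.

\medskip
The algorithm first looks for a pocket and then tries the second procedure. It starts over if a walk exceeds the bound of Lemma~\ref{lem:walk}(i) or if nothing is found. This has polynomially
small probability.
\end{proof}

\subparagraph{Bounding the work.}
We next show that the potential pays for all the rules.

\begin{lemma}\label{lem:count}
After each application of a rule, the number $m$ of arcs inserted so far is at most $4\beta n$.
\end{lemma}
\begin{proof}
One application inserts at most $n^{o(1)}(m+n)$ arcs, so by induction we may assume that $m\le n^2$. Let $D$ be the number of exhausted graph arcs, $D'$ the number of exhausted purchases, and $\Phi$ the
number of failures in layers $j>2R$.

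\medskip\noindent\emph{Buds.}
Every bud ever created is now part of a current unit, or was part of a dissolved unit, or was discarded. There are at most $n$ buds of the first kind, and they made at most $\sum_vw(v)\le4n$ purchases under
Rule~2. For the buds of the second kind, all purchases under Rule~2 are exhausted by Lemma~\ref{lem:region}.

Suppose that a bud is dissolved before its first purchase. Its exit is then incident only to the stem and the spare, and the spare carries less than one unit of flow. So the stem carries at least $U-1$ and has
slack at most~2, and the entry has price at least $0.4L-2$. Thus the base is not free, and the bud was created together with a graph arc and a purchase at the tail of that arc. Either the tail has already been
dissolved, or its price is at least $0.4L-3$. In both cases this purchase is exhausted. Hence there are at most $D'$ buds of the second kind.

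A discarded bud made fewer purchases than the bud whose opening discarded it, and the latter is of the first or second kind. We conclude that there are $O(n+D')$ nodes, tie arcs, and applications of Rules~2 and~3.

\medskip\noindent\emph{Rules 1 and 4.}
Each graph arc comes with its own purchase at its tail, which is exhausted when the tail is dissolved. By Lemma~\ref{lem:region}, Rule~1 therefore deletes at most $D'$ arcs and inserts $O(K\log n)\cdot D'$ arcs in
total. The recorded paths cause at most $n$ insertions.

\medskip\noindent\emph{Rule 5.}
Each application inserts two arcs. By Lemma~\ref{lem:atlas}(iii), at most $O(hJ)(n+D')+h(D+D')$ applications are not failures. After a failure in a layer $j\le2R$, the new arc has $s_e>500L$. Its tail then has price
more than $L$, so the accompanying purchase is exhausted. Thus there are at most $D'$ such failures. Adding everything up, we obtain
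\begin{equation}\label{eq:count}
m\le2\Phi+2hD+\beta(n+D').
\end{equation}

Now consider a failure for a pair $(u,v)$ in a layer $j>2R$. Before the pair is connected, its slack is at most $t_j+t_{j-1}/100\le1.02t_j$. Let $j-2R<i\le j-R$, so that $2t_j\le t_i\le4t_j$. By the choice of $j$ and
Lemma~\ref{lem:cover}, the pair is covered in layer~$i$. So it is joined by a walk with at most $h$ edges of that layer. Suppose that no arc of this walk is reported during the centering. Then its labels fit both the old and
the new prices, and the slack of the pair changes by at most $2hqKt_i\le0.08t_j$. This gives $s_e\le1.1t_j/(1-q)<2t_j$, which is a contradiction. Different layers have no arcs in common, so the failure causes at least $R$
reports. Hence the number of steps is at least $\Phi R/\gamma$.

A funded graph arc has yield $K/12$ and a purchase has yield $L/48$. Lemma~\ref{lem:prices}(i) now gives
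\[
\frac{\Gamma R}{\gamma}\,\Phi+\frac K{12}\,D+\frac L{48}\,D'\ \le\ 3\lambda m.
\]
By the choice of $R$, $K$, and $L$, each of $2\Phi$, $2hD$, and $\beta D'$ is at most $m/4$. With~\eqref{eq:count} we get $m\le3m/4+\beta n$.
\end{proof}

\subparagraph{When no rule applies.}
In that case the prices give an upper bound on the size of a matching.

\begin{lemma}\label{lem:tutte}
If no rule applies, then $\nu(G)-|M|<k$.
\end{lemma}
\begin{proof}
We have $t_J\le n^{-15}$, so by Lemma~\ref{lem:prices}(ii) no arc is ever assigned to layer $J$. This layer therefore covers no pair, and by Lemma~\ref{lem:cover} every eligible pair has positive slack.

Choose $\theta\in(0,1)$ uniformly at random. Call a node \emph{low} if its price is less than $\theta$, and \emph{high} otherwise. An arc leads from a high node to a low node with probability at most $\min(1,2s_e)$. By
Lemma~\ref{lem:prices}(ii), the expected total flow on such arcs is at most $2Lm$. With probability at least $3/4$, no price is within $\eta$ of $\theta$. So we can fix a $\theta$ with this property for which that flow is at
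most $3Lm$. Then no arc and no eligible pair leads from a low node to a high node. In particular, each body is entirely low or entirely high, and the entries of the units with a free base are low. All low nodes other than the
root are cheap, so by Rule~2 no bud has a low body.

Call a unit \emph{cut} if its entry is low and its body is high, and let $c$ be the number of cut units. The stem of a cut unit leads from a high node to a low node and has initial flow $U$. Apply~\eqref{eq:cons} to the set of high
nodes. The deleted arcs contribute at most $m$ in absolute value, since each contributes at most the number of its compensating arcs. Therefore $cU\le3Lm+m\le16L\beta n$, and so $c<k$.

Let $\mathcal O$ be the set of blossoms with a low body. Let $S\subset V$ contain the mate of every matched base of a unit that is cut or in $\mathcal O$, and every free base of a cut unit. Consider an edge from a blossom in
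$\mathcal O$ to a vertex $v$ outside that blossom. By Rule~4, $v$ is not outer. If $v$ is free, then by Rule~3 it is the base of a bud, and this bud is cut. If $v$ is matched, then by Rule~3 it is represented by an entry. This entry
is low, so its unit is cut or in $\mathcal O$. In both cases $v\in S$.

Thus the blossoms in $\mathcal O$ are odd components of $G-S$. Each of the $n-2|M|$ free vertices is the base of a unit that is cut or in $\mathcal O$, so $|\mathcal O|-|S|\ge n-2|M|-2c$. Every matching leaves at least
$|\mathcal O|-|S|$ vertices free. Hence $\nu(G)\le|M|+c$.
\end{proof}

\subparagraph{Putting it all together.}
Each application of a rule inserts an arc or dissolves a unit, so by Lemma~\ref{lem:count} there are $n^{1+o(1)}$ applications. By Lemma~\ref{lem:prices}(i) there are $n^{1+o(1)}$ steps and reports. Hence centering and maintaining
the atlases take $n^{1+o(1)}$ time. The time for dissolving and merging is charged to the nodes and arcs that become ghosts or become internal to a body. The recorded paths take $\lceil n/W\rceil\Lambda n^{o(1)}=n^{1+o(1)}$ expected time.

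It remains to find an applicable rule. Whether a node is cheap or expensive changes only when its spare is refreshed or replaced, so we can keep this information explicitly. That takes care of Rules~1 and~2. Rule~3 needs one pair structure,
with all keys equal. For Rule~4 we label each outer vertex with an $O(\log n)$-bit name of its blossom, and we keep the name of the largest part in a merge. For each bit position and bit value we use one pair structure. Its red vertices are
the cheap outer vertices that have this bit value, and its blue vertices are the outer vertices that have the other one.

For Rule~5, number the charts of layer $j$ with $O(\log n)$-bit integers. For a node $u$, partition the set of integers that are not numbers of charts containing $u$ into a family $\mathcal I(u)$ of $O(h\log n)$ dyadic intervals. For a chart $Z$
of layer $j-1$ and dyadic intervals $I,I'$, we use a pair structure with the following vertices.
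\begin{itemize}
\item Red: each cheap outer node $u\in Z$ whose home in layer $j$ lies in $I$ and that has $I'\in\mathcal I(u)$. Its key is $\eta+\val_Z(u)-t_j$.
\item Blue: each entry $v\in Z$ that represents a vertex, whose home in layer $j$ lies in $I'$, and that has $I\in\mathcal I(v)$. Its key is $\val_Z(v)$.
\end{itemize}
The pairs that these structures can report are exactly the candidates for layer $j$. We store only the non-empty structures, and a node lies in $O(h^2\log^2n)$ of them per layer. Whenever the status, charts, or values of a node change, we delete and
reinsert it. This amounts to $n^{1+o(1)}$ updates. By Lemmas~\ref{lem:pair} and~\ref{lem:tutte}, the proof of Proposition~\ref{prop:search} is complete.

\section{The algorithm for disks, and extensions}

For the sparse instances we use the algorithm of~\cite{OpenAI}. Given a simple graph with $n$ vertices and $m$ edges, it runs in $(n+m)^{1+o(1)}$ time and returns a maximum matching with probability at least $2/3$. Thus $\Tm(n)=n^{1+o(1)}$.

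A disk with center $p$ and radius $r$ meets one of the disks with centers $p_i$ and radii $r_i$ exactly when $\min_i(\|p-p_i\|-r_i)\le r$. This is an additively weighted nearest-neighbor query. Such queries and the corresponding updates take polylogarithmic
amortized expected time~\cite{KMRSS,Liu}. Theorem~\ref{thm:framework} now gives our main result.

\begin{theorem}\label{thm:disks}
A maximum matching in the intersection graph of $n$ disks in the plane can be computed in $n^{1+o(1)}$ expected time.
\end{theorem}

The same bound holds if the disks have two colors and only disks of different colors may be matched; we simply keep one structure per color. In particular, it applies to the problem of matching points to disks that contain them, studied in~\cite{CCCK}.

\subparagraph{Fat triangles and segments.}
De~Berg and Cabello~\cite[Section~4]{dBC} fix $O(1)$ canonical directions, and they associate $O(1)$ points and three chords of canonical direction with each fat triangle. They show that two fat triangles intersect exactly when one contains an associated point of
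the other or two of their chords meet. They also split each fat triangle into $O(1)$ triangles with two canonical sides. So an intersection is a disjunction of $O(1)$ conditions, each consisting of $O(1)$ comparisons in fixed directions and at most one test of a point
against a half-plane. Dynamic range trees~\cite{WL} with dynamic convex hulls~\cite{OvL} at the last level give $\Tn(n)=\polylog n$.

For line segments, we can count the segments that meet a query segment in $O(n^{1/3+\eps})$ time after $O(n^{4/3+\eps})$ preprocessing~\cite{AS}. We apply the logarithmic method separately to the inserted and the deleted segments, subtract the two counts, and rebuild
after every $n$ updates. This gives $\Tn(n)=O(n^{1/3+\eps})$.

\begin{theorem}
A maximum matching can be computed in $n^{1+o(1)}$ expected time in the intersection graph of $n$ fat triangles, and in $O(n^{4/3+\eps})$ expected time, for any fixed $\eps>0$, in the intersection graph of $n$ line segments.
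\end{theorem}

\subparagraph{Communication and quantum queries.}
If only accesses to $G$ are counted, then the sparse instances are free, since they consist of edges that are already known. Two players who each hold part of $E$ can answer a neighbor test by sending one bit each. Grover search answers a neighbor test with error
probability $n^{-3}$ using $O(\sqrt n\log n)$ queries to the adjacency matrix.

\begin{corollary}
Let $G$ be an arbitrary graph on $n$ vertices. Two players with shared randomness who each hold part of its edges can compute a maximum matching with $n^{1+o(1)}$ bits of communication in expectation. A quantum algorithm can compute a maximum matching, with bounded error,
using $n^{3/2+o(1)}$ queries to the adjacency matrix.
\end{corollary}

\section{Concluding remarks}

We have shown that maximum matching can be solved in almost-linear time in every class of graphs that has a fast dynamic neighbor test, and in particular in disk graphs. For segments the exponent $4/3$ is probably the right one. Take an odd number $\ell$ of pairwise crossing
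lines and a set of distinct points. Their intersection graph has a matching with more than $(\ell-1)/2$ edges exactly when some point lies on some line. This is Hopcroft's problem, which needs $\Omega(n^{4/3})$ time in a restricted model~\cite{Erickson}.

The factor $n^{o(1)}$ in our bounds is large, and it remains open whether $O(n\polylog n)$ time is possible for disks. It would also be interesting to derandomize the reduction. Apart from the two subroutines in Theorem~\ref{thm:framework}, randomness is used only in
Lemma~\ref{lem:bridge}. Finally, our search does not handle edge weights, so it says nothing about non-bipartite minimum-length matchings of points in the plane.

\end{document}
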